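\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\kzerox}{k_0\langle X\rangle}
\newcommand{\konex}{k_1\langle X\rangle}
\newcommand{\vo}{\mathsf{o}}
\newcommand{\va}{\mathsf{a}}
\newcommand{\vb}{\mathsf{b}}
\newcommand{\vx}{\mathsf{x}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Matrix algebras for which the identities and the central polynomials are not finitely based}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bekh-Ochir and Rankin answered a question of Okhitin by showing that, in characteristic $p>2$, the
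$T$-space of central polynomials of an infinite-dimensional Grassmann algebra has no finite basis. It has
remained open whether this can happen for a finite-dimensional algebra, and whether the central
polynomials of an algebra can fail to be finitely generated as a $T$-subalgebra. It has also remained open
whether a finite-dimensional associative algebra can fail to have a finite basis of identities.

We show that full matrix algebras settle all three questions, in every positive characteristic. For each
prime $p$ there is an $N_0$ such that, if $k$ is an infinite field of characteristic $p$ and $N\ge N_0$, then
the identities of $M_N(k)$ are not finitely based, and the central polynomials of $M_N(k)$ are not finitely
generated even as a $T$-subalgebra. Over every other field, the central polynomials of each
finite-dimensional algebra are finitely based.
\end{abstract}

\section{Introduction and preliminaries}

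Let $k$ be a field and let $X=\{x_i\mid i\ge0\}$. We write $F=\konex$ for the free unitary associative
$k$-algebra on $X$, and $\kzerox$ for its ideal of polynomials with zero constant term. A subspace,
subalgebra or ideal of $F$ (or of $\kzerox$) that is stable under all endomorphisms is a $T$-space,
$T$-subalgebra or $T$-ideal, respectively. A $T$-space or $T$-ideal is \emph{finitely based} if it is generated
as such by a finite set. We put $[a,b]=ab-ba$ and $[a,b,c]=[[a,b],c]$, and $T^{(3)}$ is the $T$-ideal
generated by $[x_1,x_2,x_3]$.

For an associative algebra $A$, let $T(A)$ be the $T$-ideal of identities of $A$, and let $CP(A)$ be the set
of polynomials all of whose values on $A$ are central. Then $CP(A)$ is a $T$-subalgebra that contains $T(A)$.
If $A$ has a central polynomial in $\kzerox$ that is not an identity, as every $M_N(k)$ does \cite{Fo}, then
$CP(A)$ is, up to constants, the $T$-space studied in \cite{BR}. A finite generating set in $\kzerox$ yields one
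in $F$, so it is enough to prove our negative results in $F$.

By a \emph{substitution} we mean an endomorphism of $F$ that maps $\kzerox$ into itself. A graded space on
which the substitutions act is \emph{boundedly generated} if, for some $D$, it is spanned by the images under
substitutions of its elements of degree at most $D$.

Okhitin \cite{Ok} proved that $CP(M_2(k))$ is finitely based in characteristic zero, and asked whether the
same holds for other algebras. In characteristic zero, every $T$-ideal is finitely based (Kemer \cite{Ke}), and
so is every $T$-space (Shchigolev \cite{Sh01}). Both statements fail in positive characteristic, by work of
Belov \cite{Be}, Grishin \cite{Gr99} and Shchigolev \cite{Sh99,Sh00}. For $p>2$, Bekh-Ochir and Rankin
\cite{BR} showed that the central polynomials of the infinite-dimensional Grassmann algebras are not finitely
based; see also \cite{BKKS,Gr10}. Those $T$-spaces are, however, finitely generated as $T$-subalgebras.
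Three questions have remained.
\begin{enumerate}
\item Is there a finite-dimensional algebra $A$ over an infinite field of characteristic $p>0$ for which $CP(A)$
is not finitely based? This is Problem 2 of Gon\c{c}alves, Krasilnikov and Sviridova \cite{GKS}, who obtained
such examples for the central polynomials in a fixed number of variables.
\item Is there an algebra $A$ for which $CP(A)$ is not finitely generated as a $T$-subalgebra? This is Problem
1 of Deryabina and Krasilnikov \cite{DK}, who solved its $\mathbb Z/2\mathbb Z$-graded analogue.
\item Is there a finite-dimensional associative algebra $A$ for which $T(A)$ is not finitely based? This is
recorded as open in \cite{BCD}. Drensky has conjectured that $M_2(k)$ is an example when $k$ is infinite of
characteristic 2; see \cite{Dr,Sa}.
\end{enumerate}

We shall prove (Theorem \ref{main}) that if $k$ is an infinite field of characteristic $p>0$, then $M_N(k)$
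answers all three questions in the affirmative for every $N\ge N_0(p)$. Corollary \ref{anyfield} extends the answer
to the second question to finite fields, and Theorem \ref{classification} shows that finite-dimensional
examples exist over no fields other than the infinite fields of positive characteristic. The number $N_0(p)$ is
computable but enormous. We obtain nothing for small $N$, and so Drensky's conjecture remains open. The
obstruction that we find lies in $T(M_N(k))$, and we do not decide whether $CP(M_N(k))$ is finitely based
modulo $T(M_N(k))$.

The proof begins with the polynomials $w_m$ of \cite{Sh00,BR} (Section \ref{sec:centre}). The use of auxiliary
variables to turn a $T$-space without a finite basis into a $T$-ideal without one goes back to \cite{Be,Gr99,Sh99}.
Here the $T$-ideal is prescribed, and the work consists in finding such a $T$-space in it. We pass from
matrices to quivers (Section \ref{sec:quivers}), show that quivers can impose any finite system of linear
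conditions of a certain kind (Section \ref{sec:systems}), and then choose a system that expresses the
centrality of $w_m$ (Section \ref{sec:main}).

We need one result from invariant theory. Let $R=F/T(M_n(k))$ be the algebra of generic $n\times n$ matrices
over an infinite field $k$. Let $\widetilde R$ be the algebra generated by $R$ and the coefficients
$\sigma_1(f),\ldots,\sigma_n(f)$ of the characteristic polynomials of the elements $f\in\kzerox$, evaluated at the
generic matrices. Zubkov's description of the relations of $\widetilde R$ has the following consequence.

\begin{lemma}[\cite{Zu}; see Section 2 of \cite{Do}]\label{zubkov}
There is an algebra homomorphism from $\widetilde R$ to $F/(f^n\mid f\in\kzerox)$ that maps the $i$th generic
matrix to $x_i$ and each $\sigma_j(f)$, $f\in\kzerox$, to $0$.
\end{lemma}

Until Corollary \ref{anyfield}, $k$ is an infinite field of characteristic $p>0$, and
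$$
 n=p\ \text{ if } p>2,\qquad n=4\ \text{ if } p=2.
$$
We shall use the fact that, for a vector space $V$ over $k$, the symmetric tensors in $V^{\otimes s}$ are spanned by
the tensors $z^{\otimes s}$, $z\in V$.

\section{For every $p$, the centre of $F/U$ is not boundedly generated}\label{sec:centre}

\begin{definition}
Let $U$ be the ideal of $F$ generated by $T^{(3)}$ and all $f^n$, $f\in\kzerox$, and let $Z$ be the preimage in
$F$ of the centre of $F/U$. For $m\ge1$, let
$$
 w_m=\prod_{i=1}^m[x_{2i-1},x_{2i}]\,x_{2i-1}^{p-1}x_{2i}^{p-1}.
$$
\end{definition}

Commutators are central modulo $T^{(3)}$. Since $a[a,b]=[a,ab]$, we have
$[a,c][a,b]\equiv[a[a,b],c]\equiv0$ modulo $T^{(3)}$. It follows that $w_m$ is central modulo $T^{(3)}$.

For $p>2$, the result of this section is a form of the theorem of \cite{BR,BKKS,Gr10}. We give a proof that
includes $p=2$. Writing commutators as products of differentials is an idea familiar from \cite{FS}.

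Fix $m$, and let $\Lambda$ be the Grassmann algebra on $\theta_1,\ldots,\theta_{2m+2}$, with $\theta_i^2=0$. Adjoin
elements $y_1,\ldots,y_{2m+2}$ that commute with $\Lambda$ and satisfy $[y_i,y_j]=\theta_i\theta_j$. The result is an
iterated Ore extension of $\Lambda$, so it is $\Lambda$-free on the ordered monomials in the $y_i$, for any chosen
order. The $\Lambda$-linear derivations $\partial_i=\partial/\partial y_i$ commute, and $d=\sum_i\theta_i\partial_i$
satisfies $d^2=0$ and $[y_i,a]=\theta_i\,da$.

The elements $y_i^p$ (if $p>2$), or $y_i^2+\theta_iy_i$ (if $p=2$), are central and are annihilated by $d$. Let $E$
be the quotient by the ideal that they generate. Then $d$ acts on $E$, and $E$ is $\Lambda$-free on the ordered
monomials with all exponents less than $p$. We give $y_i$ and $\theta_i$ the $i$th unit vector as their multidegree.
This makes $E$ a graded algebra, and $d$ preserves the grading.

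Let $W$ be the nonunitary subalgebra of $E$ generated by the $y_i$. For $a\in E$, let $\lambda(a)$ be the coefficient
of $\theta_1\cdots\theta_{2m}y_1^{p-1}\cdots y_{2m}^{p-1}$ in $a$. Since $\partial_i$ lowers the exponent of $y_i$,
we have $\lambda\circ d=0$.

\begin{lemma}\label{testalgebra}
Let $a,b\in k+W$.
\begin{enumerate}
\item[(i)] $da$ commutes with $W$, $[a,b]=da\,db$, $(da)^2=0$, and $\lambda(ab)=\lambda(ba)$.
\item[(ii)] Every element of $U$ is an identity of $W$.
\item[(iii)] Let $w$ be a word of length at least $2$ in the $y_i$. A product of elements of $W$ in which $p$ of
the factors are equal to $w$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $[y_i,da]=\theta_id^2a=0$. Hence, for fixed $b$, both $a\mapsto[a,b]$ and $a\mapsto da\,db$ are
derivations on $k+W$. They agree on the $y_i$, so they are equal. Thus $(da)^2=[a,a]=0$, and
$[a,b]=d(a\,db)$ is annihilated by $\lambda$.

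(ii) By (i), $[a,b]$ is central in $W$ and has square zero. Sorting the factors gives, for $j\ge2$,
\begin{align*}
 (ab)^j&=a^jb^j+\tbinom j2[b,a]a^{j-1}b^{j-1},\\
 (a+b)^j&=\textstyle\sum_i\binom ji a^ib^{j-i}+\binom j2[b,a](a+b)^{j-2}.
\end{align*}
Now $n$ is a power of $p$ and $p$ divides $\binom n2$, so $a\mapsto a^n$ is additive and multiplicative. Since
$y_i^n=0$, it vanishes on $W$.

(iii) Collect the factors $w$, using $[w,c]=dw\,dc$ and $(dw)^2=0$. This shows that the product lies in the ideal
generated by $w^p$ and $w^{p-1}dw$. Write $w=ab$, where $b$ is the last letter. In a product that contains $da$
or $db$, the elements $a$ and $b$ commute, so
$$
 w^{p-1}dw=a^{p-1}b^p\,da+a^pb^{p-1}\,db.
$$
If $p>2$, then (ii) gives $w^p=w^{p-1}dw=0$. If $p=2$, then
$$
 w^2=a^2b^2+(a\,da)(b\,db),\qquad w\,dw=(a\,da)b^2+a^2(b\,db).
$$
Both vanish when $a$ is a letter, since $y_i^2=y_i\,dy_i$. They then vanish for all longer $a$ by induction.
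\end{proof}

\begin{proposition}\label{centre}
The polynomial $w_m$ is not in the span of $U$ and the images under substitutions of the elements of $Z$ of degree
less than $2mp$.
\end{proposition}

\begin{proof}
Let $W'$ be the nonunitary subalgebra generated by $y_1,\ldots,y_{2m}$. Map $x_i$ to $y_i$ for $1\le i\le2m$, map the
other variables to $0$, and apply $\lambda$. This sends $U$ to $0$ and $w_m$ to $1$. It therefore suffices to show
that $\lambda(f(g_1,\ldots,g_l))=0$ whenever $f\in Z$, $\deg f<2mp$, and $g_1,\ldots,g_l\in W'$.

Put $y=y_{2m+1}$ and $\theta=\theta_{2m+1}$, fix $i$, and let $h=f(g_1,\ldots,g_i+y,\ldots,g_l)$. By Lemma
\ref{testalgebra} (ii), $0=[y_{2m+2},h]=\theta_{2m+2}\,dh$. As $dh$ does not involve the index $2m+2$, we get
$dh=0$. Write the part of the formal expansion of $h$ that is linear in $y$ as $\sum_ja_jyb_j$, with
$a_j,b_j\in k+W'$. By the grading, $\sum_jd(a_jyb_j)=0$. Now $[a,y]=-\theta\,da$, so
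$$
 d(ayb)=y\,d(ab)+\theta(ab-da\,db)=y\,d(ab)+\theta\,ba.
$$
Using the basis in which $y$ comes first, we obtain $\sum_jb_ja_j=0$. Hence $\lambda(\sum_ja_jgb_j)=0$ for every
$g\in W'$.

Write $g_i=\sum_wc_{i,w}w$, where $w$ runs over a finite set of nonempty words in $y_1,\ldots,y_{2m}$, and regard
$\lambda(f(g_1,\ldots,g_l))$ as a polynomial in the scalars $c_{i,w}$. We have just shown that all its partial
derivatives vanish, so every exponent in it is divisible by $p$. By Lemma \ref{testalgebra} (iii), no monomial that
involves a word of length at least 2 can occur. The coefficient of any other monomial is a linear combination of
values of $\lambda$ on products of fewer than $2mp$ letters, and these values are zero by the grading.
\end{proof}

\section{The identities of $M_N(k)$ determine those of quivers}\label{sec:quivers}

We compose paths from left to right, and matrices act on row vectors. The next lemma uses the device by which
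Formanek \cite{Fo} constructed central polynomials.

\begin{lemma}\label{lifting}
Let $P$ be the path algebra of a quiver with finitely many vertices. Let $\xi\in P$ be of positive degree and
homogeneous in each arrow, and suppose that $\xi$ vanishes on all representations of total dimension at most $N$.
Then $\xi$ is a value on $P$ of an identity of $M_N(k)$.
\end{lemma}

\begin{proof}
Let the arrow $z$ have degree $d_z$ in $\xi$. In each path of $\xi$, number the occurrences of $z$ from left to
right. For each $z$ and $1\le j\le d_z$, take commuting indeterminates $s_{z,j}$ and $t_{z,j}$, attached to the source and
the target of $z$, respectively. Let $g=\prod(\tau-\tau')$, the product being over all ordered pairs of these
indeterminates that are attached to different vertices.

Regard the arrows as noncommuting variables, and let $y$ be one more variable. A monomial
$\prod s_{z,j}^{\alpha_{z,j}}t_{z,j}^{\beta_{z,j}}$ acts on the words of $\xi$ by replacing the $j$th occurrence of $z$
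with $y^{\alpha_{z,j}}zy^{\beta_{z,j}}$. Extend this action linearly, and let $h$ be the result of applying $g$ to
$\xi$. In $P$, take for $y$ a combination of the vertex idempotents with distinct coefficients. Then $h$ takes the value
$\gamma\xi$, with $\gamma\ne0$.

It remains to show that $h\in T(M_N(k))$. By Zariski density we may assume that $y=\sum_i\mu_iE_i$, where the $E_i$
are the diagonal matrix units. The value of $h$ is a sum over all ways of assigning an index $i$ to each of the
commuting indeterminates. In the term that belongs to an assignment, the $j$th occurrence of $z$ is replaced by
$E_izE_{i'}$, where $i$ and $i'$ are the indices of $s_{z,j}$ and $t_{z,j}$, and the coefficient is the corresponding
value of $g$. Let $I_c$ be the set of indices assigned at the vertex $c$. The coefficient is zero unless the sets $I_c$
are pairwise disjoint.

Fix such a disjoint family, put $E^c=\sum_{i\in I_c}E_i$, and for $z\colon c\to c'$ let $H_z=E^cM_N(k)E^{c'}$. The sum
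of the terms with this family is the value of $\xi$, regarded as multilinear in the numbered occurrences, on a tensor in
$\bigotimes_zH_z^{\otimes d_z}$. Since $g$ is symmetric in the indeterminates attached to any one vertex, this tensor is
symmetric in the factors of each $H_z^{\otimes d_z}$. So it is a linear combination of tensors
$\bigotimes_za_z^{\otimes d_z}$. The sum is therefore a linear combination of values of $\xi$ on representations with
spaces $k^NE^c$, and these values are zero.
\end{proof}

\begin{definition}
A \emph{network} $Q$ is a finite quiver without isolated vertices, with two distinguished vertices $\vo$ and $\vx$.
Each arrow has a positive integer \emph{multiplicity}, and each vertex $c\ne\vo$ has a positive integer
\emph{weight} $\wt(c)$, with $\wt(\vx)=1$. In addition to the arrows of $Q$, we attach the elements of $X$ as loops
at $\vx$.

A \emph{strand} is a path of positive length from $\vo$ to $\vo$ that does not meet $\vo$ in between. In the
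commutative polynomial algebra on the strands, let $S(Q)$ be the span of the monomials in which each arrow of $Q$ occurs
exactly as often as its multiplicity. The loops in $X$ may occur any number of times.

A \emph{representation} of $Q$ consists of nonzero finite-dimensional spaces $V_c$, with $V_\vo=k$, and a linear map
for each arrow and each loop. Its \emph{cost} is
$$
 \sum_{c\ne\vo}\wt(c)(\dim V_c-1).
$$
Each strand then has a value in $k$. For an integer $B\ge0$, let $I(Q,B)$ be the space of all elements of $S(Q)$ that
vanish on every representation of cost at most $B$.
\end{definition}

We grade $S(Q)$ by the degree in $X$. Substitutions act on $S(Q)$, and they preserve $I(Q,B)$. Since $k$ is infinite,
$I(Q,B)$ is spanned by elements that are homogeneous in each variable of $X$.

\begin{proposition}\label{transfer}
Let $N\ge2B+2+\sum_{c\ne\vo}\wt(c)$. Suppose that for some $D$, every commutator $[f,h]$ with $f\in F$ and
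$h\in T(M_N(k))$ lies in the $T$-ideal generated by the identities of $M_N(k)$ of degree at most $D$. Then $I(Q,B)$ is
boundedly generated.
\end{proposition}

\begin{proof}
Put $\wt(\vo)=N-B-\sum_{c\ne\vo}\wt(c)$, so that $\wt(\vo)\ge B+2$. Replace each vertex $c$ by a chain
$c_1\to\cdots\to c_{\wt(c)}$. Arrows that entered $c$ now enter $c_1$, and arrows that left $c$ now leave
$c_{\wt(c)}$. Let $P$ be the path algebra of the new quiver, including the loops $X$. Let $e$ and $e'$ be the
idempotents of the first and last vertices of the chain of $\vo$; they are orthogonal.

Let $P_0$ be the span of the paths in $ePe'$ that use each arrow of $Q$ as often as its multiplicity. These paths
correspond to ordered sequences of strands, so forgetting the order gives a surjection $P_0\to S(Q)$. We may assume that
$P_0\ne0$. All the paths in $P_0$ have the same degree in each arrow outside $X$. Let $\ell$ be the sum of these degrees.

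We claim that $\xi\in P_0$ vanishes on all representations of total dimension at most $N$ if and only if its image lies
in $I(Q,B)$. A representation of $Q$ of cost at most $B$ gives one of total dimension at most $N$, by taking identity
maps along the chains. This proves one implication. For the other, consider a representation of total dimension at most
$N$. If one of its spaces is zero, then $\xi$ vanishes. Otherwise, factor the composite map of each chain through a
smallest space $V_c$ of that chain. Then $\sum_c\wt(c)\dim V_c\le N$, which forces $\dim V_\vo=1$, and we obtain a
representation of $Q$ of cost at most $B$. The value of $\xi$ is the value of its image, multiplied by the composite map
of the chain of $\vo$. The claim follows.

Now let $\zeta\in I(Q,B)$ be homogeneous in each variable of $X$, and lift it to $\xi\in P_0$ of the same multidegree.
By Lemma \ref{lifting}, $\xi$ is a value of an identity $h$. Since $[e,\xi]=\xi$, the hypothesis shows that $\xi$ is a
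linear combination of values $g(\alpha_1,\alpha_2,\ldots)$, where the $\alpha_i$ lie in $P$ and $g$ is an identity of degree at
most $D+2$.

Project this equation onto $P_0$. We may then discard from the $\alpha_i$ all paths with more than $\ell$ arrows outside
$X$. In the remaining paths, replace each maximal nonempty subword in $X$ by a new variable of $X$. This gives elements $\beta_i$
of degree at most $\ell+1$ in $X$, and a substitution that maps each $\beta_i$ to $\alpha_i$. The element
$g(\beta_1,\beta_2,\ldots)$ vanishes on all representations of total dimension at most $N$. So does its projection onto $P_0$,
because $k$ is infinite. By the claim, the image of this projection lies in $I(Q,B)$. Hence $\zeta$ is a linear combination of
images under substitutions of elements of $I(Q,B)$ of degree at most $(D+2)(\ell+1)$.
\end{proof}

\section{Linear systems are realized by networks}\label{sec:systems}

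\begin{definition}\label{core}
Let $r=23n$. The network $Q_0$ has vertices $\vo,\va,\vx,\vb$, with $\wt(\vb)=rn$ and $\wt(\va)=r^2n$. It has arrows
$$
 e_1,\ldots,e_{2r}\colon\vo\to\va,\qquad f_1,\ldots,f_r\colon\vb\to\vo,\qquad f_{r+1},\ldots,f_{2r}\colon\va\to\vo
$$
of multiplicity $1$, and arrows $u\colon\va\to\vx$ and $v\colon\vx\to\vb$ of multiplicity $r$. For $\pi\in S_{2r}$ and
$t=t_1\otimes\cdots\otimes t_r\in F^{\otimes r}$, put
$$
 [\pi;t]=\prod_{j\le r}(e_{\pi(j)}u\,t_j\,vf_j)\prod_{j>r}(e_{\pi(j)}f_j),
$$
and extend linearly in $t$. We write $I_0(B)$ for $I(Q_0,B)$. The \emph{type} of a representation is
$(\dim V_\va,\dim V_\vb,\dim V_\vx)$.
\end{definition}

Each element of $S(Q_0)$ has a unique expression as $\sum_\pi[\pi;t_\pi]$. Let $\cN_\delta$ be the space of tensors in
$F^{\otimes r}$ that are annihilated by $\rho_1\otimes\cdots\otimes\rho_r$ for all unitary homomorphisms
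$\rho_i\colon F\to M_\delta(k)$. Then
$$
 F^{\otimes r}/\cN_\delta=(F/T(M_\delta(k)))^{\otimes r},
$$
and if $t\in\cN_\delta$, then $[\pi;t]$ vanishes on every representation with $\dim V_\vx\le\delta$.

We shall test membership in $\cN_\delta$ as follows. Let $V_\vx$ be the direct sum of the representations
$\rho_1,\ldots,\rho_r$. Let $\xi_i$ be a vector in the $i$th summand, and let $\phi_i$ be a functional that vanishes on the
other summands. Then $t\in\cN_\delta$ if and only if every functional of the form
\begin{equation}\label{coefficient}
 t_1\otimes\cdots\otimes t_r\longmapsto\prod_{i=1}^r(\xi_it_i\phi_i)
\end{equation}
vanishes at $t$.

\begin{lemma}\label{separation}
If $\sum_\pi[\pi;t_\pi]$ vanishes on all representations of type $(2r,r,r\delta)$, then each $t_\pi$ lies in $\cN_\delta$.
\end{lemma}

\begin{proof}
Fix $\pi$, and let $e_1,\ldots,e_{2r}$ be a basis of $V_\va$. For $j\le r$, arrange that $e_{\pi(j)}u=\xi_j$ and
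$vf_j=\phi_j$. For $j>r$, let $e_{\pi(j)}u=0$, and let $f_j$ be the coordinate functional of $e_{\pi(j)}$. The value of the sum is
then the value of (\ref{coefficient}) at $t_\pi$.
\end{proof}

\begin{definition}
A \emph{linear system} has finitely many unknowns $t_j\in F^{\otimes r}$ and finitely many equations
$$
 \sum_j\gamma_{ij}\,m_j(t_j)\in I_0(B_i),\qquad i=1,\ldots,q.
$$
Here the $\gamma_{ij}$ and the $B_i\ge0$ are integers, and each $m_j$ is a fixed permutation of the tensor factors,
followed by a map $t\mapsto[\pi_j;t]$.
\end{definition}

The solutions of a linear system form a graded space on which the substitutions act.

\begin{proposition}\label{realization}
For each linear system there are a network $Q$, an integer $B$, and a linear map from $I(Q,B)$ onto the space of solutions
that preserves degrees and commutes with substitutions. The pair $(Q,B)$ depends only on the system and on $p$.
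\end{proposition}

\begin{proof}
Put $B^*=\max_iB_i$ and $\delta=B^*+1$.

\smallskip\noindent
\emph{Step 1: a normal form.} We may assume that $m_j(t)=[\pi_j;t]$ and that $1\le\gamma_{ij}\le p$. Introduce new unknowns
$t_j'$ and $t_{ijl}$, for $1\le l\le\gamma_{ij}$, and replace the system by
$$
 m_j(t_j)+m_j(t_j')\in I_0(B^*),\quad m_j(t'_j)+m_j(t_{ijl})\in I_0(B^*),\quad \sum_{j,l}m_j(t_{ijl})\in I_0(B_i).
$$
The solutions of the new system project onto those of the old one. All coefficients are now 0 or 1, and the sets of
equations in which the various unknowns occur are distinct and nonempty. After renumbering, we may thus assume that the
unknowns $t_{\pi,\eta}$ are indexed by a set $\cD_1\subseteq S_{2r}\times(\{0,1\}^q\setminus\{0\})$, and that the equations are
\begin{equation}\label{normal}
 \sum_{(\pi,\eta)\in\cD_1,\ \eta_i=1}[\pi;t_{\pi,\eta}]\in I_0(B_i),\qquad i=1,\ldots,q.
\end{equation}
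Let $\cD=\cD_1\cup(S_{2r}\times\{0\})$.

All the arrows that we add below have multiplicity 1. A \emph{routing} at a new vertex is a bijection from its incoming
arrows to its outgoing arrows. A \emph{switch} is a vertex with two of each, and its routings are called 0 and 1.

Add to $Q_0$ switches $\mathsf h_1,\ldots,\mathsf h_q$, each with two arrows from $\vo$ and two arrows to $\vo$. There are
now $n_1=2r+2q$ arrows $\alpha_1,\ldots,\alpha_{n_1}$ that leave $\vo$. There are equally many that enter $\vo$, and we call
these the ports $1,\ldots,n_1$. Regard $\eta$ as a list of routings at the $\mathsf h_i$. A pair $(\pi,\eta)$ then defines a
permutation $\Pi\in S_{n_1}$, where $\Pi(i)$ is the port reached from $\alpha_i$. Distinct pairs give distinct permutations,
and we identify the pair with $\Pi$.

\smallskip\noindent
\emph{Step 2: recognizing $\cD$ by disjoint paths.} This step is in the style of the reductions in \cite{EIS}. Redirect
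port $l$ so that it ends at a new vertex $\mathsf p_l$. Add vertices $\mathsf p'_1,\ldots,\mathsf p'_{n_1}$, with arrows
$\beta_i\colon\mathsf p'_i\to\vo$. Add vertices $\mathsf t$ and $\mathsf t'$, and for each $\Pi\in\cD$, a \emph{track}
$$
 \mathsf t\to\mathsf c_{\Pi,1}\to\mathsf c'_{\Pi,1}\to\mathsf c_{\Pi,2}\to\cdots\to\mathsf c_{\Pi,n_1}\to\mathsf c'_{\Pi,n_1}\to\mathsf t',
$$
together with arrows $\mathsf p_l\to\mathsf c_{\Pi,l}$ and $\mathsf c'_{\Pi,l}\to\mathsf p'_{\Pi^{-1}(l)}$ for all $l$. Put
$n_2=n_1+|\cD|-1$, and for $n_1<i\le n_2$, add arrows $\alpha_i\colon\vo\to\mathsf t$ and $\beta_i\colon\mathsf t'\to\vo$.
Finally, add arrows from or to $\vo$ so that each vertex of this step has equal indegree and outdegree. Extend the numbering
so that $\beta_1,\ldots,\beta_{n_3}$ are all the arrows that enter $\vo$.

Apart from the loops $X$, there is no oriented cycle that avoids $\vo$. So a triple $(\pi,\eta,\nu)$, where $\nu$ is a list
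of routings at the vertices of this step, divides the arrows into strands. Call the triple \emph{good} if, for every
$i\le n_2$, the strand that begins with $\alpha_i$ ends with $\beta_i$. We claim that
\begin{equation}\label{good}
 (\pi,\eta,\nu)\text{ is good for some }\nu\iff(\pi,\eta)\in\cD.
\end{equation}

Suppose that $\Pi=(\pi,\eta)\in\cD$. For $i\le n_1$ and $l=\Pi(i)$, send the $i$th strand through $\mathsf p_l$,
$\mathsf c_{\Pi,l}$, $\mathsf c'_{\Pi,l}$ and $\mathsf p'_i$. Send the strands with $n_1<i\le n_2$ along the other tracks, and
complete the routings in any way. This gives a good triple.

Conversely, in a good triple the strands with $n_1<i\le n_2$ occupy $|\cD|-1$ whole tracks. Let $\Pi$ be the remaining track. The
strand through port $l$ must use the arrow $\mathsf c_{\Pi,l}\to\mathsf c'_{\Pi,l}$. It cannot go further along the track, since
it would then either need an arrow that is used by the strand through port $l+1$, or reach $\mathsf t'$. So it goes to
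$\mathsf p'_{\Pi^{-1}(l)}$, and hence $(\pi,\eta)=\Pi$. This proves (\ref{good}).

\smallskip\noindent
\emph{Step 3: recognizing good triples by circuits.} For $1\le i\le n_2$ and $i<j\le n_3$, take a new switch
$\mathsf s_{ij}$, and let $K$ be the number of these switches. Order them so that $\mathsf s_{ij}$ precedes $\mathsf s_{i'j'}$ if
$i>i'$, or if $i=i'$ and $j<j'$. Subdivide the arrows so that both $\alpha_i$ and $\beta_j$ pass through $\mathsf s_{ij}$, the
switches on each arrow being met in increasing order. Routing 0 at $\mathsf s_{ij}$ is the one that follows $\alpha_i$ and
$\beta_j$. The resulting quiver is $Q$.

A \emph{configuration} $(\pi,\eta,\nu,s)$, with $s\in\{0,1\}^K$, divides the arrows into strands and, possibly, circuits that avoid
$\vo$. We claim that
\begin{equation}\label{circuits}
 (\pi,\eta,\nu)\text{ is good}\iff(\pi,\eta,\nu,s)\text{ has no circuit, for every }s.
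\end{equation}
If the triple is good, then for $s=0$ every strand meets its switches $\mathsf s_{ij}$ in increasing order. Thus, for any $s$, the
next such switch after a given one comes later in the order, and there can be no circuit. If the triple is not good, let $i$ be
least such that the strand beginning with $\alpha_i$ does not end with $\beta_i$. It ends with some $\beta_j$, $j>i$, and so it
passes through $\mathsf s_{ij}$ twice. Changing the routing at this one switch creates a circuit. This proves (\ref{circuits}).

\smallskip\noindent
\emph{Step 4: weights and values.} Put $H=2B^*+1$. Give $\mathsf h_i$ the weight $H-B_i$, and give each vertex of Step 2 the weight
$H+1$. Call a new vertex \emph{collapsed} in a representation if its space has dimension 1, and \emph{free} if the dimension equals
its indegree. Choose $H'>H$ larger than the total cost, at the vertices other than the $\mathsf s_{ij}$, of a representation of type
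$(2r,r,r\delta)$ in which every new vertex is free. Give each $\mathsf s_{ij}$ the weight $H'$, and put $B=KH'+H$.

An element $\zeta\in S(Q)$ is the same thing as a family of tensors $t_{\pi,\eta,\nu,s}\in F^{\otimes r}$ that is zero on the
configurations with circuits. Here the $j$th tensor factor is what stands between $u$ and $v$ just before $f_j$.

The value of $\zeta$ is linear in each arrow of multiplicity 1. So to decide whether $\zeta$ vanishes on all representations with given
spaces, we may take each such arrow to be the tensor product of a functional on its source and a vector in its target. The strands then
factor at these arrows, and up to a common scalar from $\vo$, the value is
\begin{equation}\label{value}
 \sum_{\pi,\eta,\nu,s}[\pi;t_{\pi,\eta,\nu,s}]\prod_c\chi_c.
\end{equation}
In this formula, $[\pi;\,\cdot\,]$ is evaluated on the induced representation of $Q_0$, and $c$ runs over the new vertices. The number
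$\chi_c$ is the product of the pairings of the incoming vectors with the outgoing functionals at $c$, matched by the routing at $c$. The
data on $Q_0$ and at the different new vertices can be chosen independently. If $c$ is collapsed, then $\chi_c$ does not depend on the
routing, and can be made equal to 1. If $c$ is free, then by using dual bases we can make $\chi_c$ equal to 1 for one prescribed routing
and to 0 for the others.

\smallskip\noindent
\emph{Step 5: the map.} For $\zeta\in I(Q,B)$ and any pair $(\pi,\eta)$, put
$$
 t_{\pi,\eta}=\sum_\nu t_{\pi,\eta,\nu,0}.
$$
We send $\zeta$ to $(t_{\pi,\eta})_{(\pi,\eta)\in\cD_1}$. This map preserves degrees and commutes with substitutions. We show that its
values are solutions.

Collapse one switch $\mathsf s_{ij}$, let all the other new vertices be free, and use type $(2r,r,r\delta)$. The cost is at most $B$. By
(\ref{value}) and Lemma \ref{separation},
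$$
 t_{\pi,\eta,\nu,s}+t_{\pi,\eta,\nu,s'}\in\cN_\delta
$$
whenever $s$ and $s'$ differ in exactly one place. Hence $t_{\pi,\eta,\nu,0}\equiv\pm t_{\pi,\eta,\nu,s}$ modulo $\cN_\delta$, for every $s$. By
(\ref{good}) and (\ref{circuits}), $t_{\pi,\eta}\in\cN_\delta$ when $(\pi,\eta)\notin\cD$.

Next, let every switch of Step 3 be free, with prescribed routing 0, and let $\mathsf h_i$ be free, with prescribed routing 1. Collapse the
other new vertices, and take any representation of $Q_0$ of cost at most $B_i$. The total cost is at most $B$, so
$\sum_{\eta_i=1}[\pi;t_{\pi,\eta}]$ vanishes on this representation. Since $\dim V_\vx\le\delta$, the pairs outside $\cD$ contribute nothing.
This is (\ref{normal}).

\smallskip\noindent
\emph{Step 6: surjectivity.} Given a solution of (\ref{normal}), put $t_{\pi,0}=-\sum_{\eta\ne0}t_{\pi,\eta}$, the sum being over the pairs
in $\cD_1$. For each $(\pi,\eta)\in\cD$, choose one $\nu$ that makes the triple good, and put
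$$
 t_{\pi,\eta,\nu,s}=(-1)^{|s|}t_{\pi,\eta}\qquad\text{for all }s,
$$
where $|s|$ is the number of entries equal to 1. Let all the other tensors be zero. By (\ref{circuits}), this defines an element
$\zeta\in S(Q)$, and the formula of Step 5 returns the given solution. It remains to show that $\zeta\in I(Q,B)$.

Consider a representation of cost at most $B$. If some $\mathsf s_{ij}$ is collapsed, then the terms of (\ref{value}) cancel in pairs.
Otherwise, the remaining vertices cost at most $H$ in all. Then every vertex of Step 2 is collapsed. Moreover, since $2(H-B^*)>H$, at most one
$\mathsf h_i$ is not collapsed. If all the $\mathsf h_i$ are collapsed, then (\ref{value}) is a multiple of
$\sum_{\cD}[\pi;t_{\pi,\eta}]=0$. If $\mathsf h_i$ is not collapsed, then the representation of $Q_0$ costs at most $B_i$, and (\ref{value}) is a linear
combination of the values of
$$
 \sum_{\eta_i=1}[\pi;t_{\pi,\eta}]\qquad\text{and}\qquad\sum_{\eta_i=0}[\pi;t_{\pi,\eta}].
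$$
The first value is zero by (\ref{normal}), and the second is its negative.
\end{proof}

\section{For large $N$, $CP(M_N(k))$ is not finitely based}\label{sec:main}

We now construct a linear system whose space of solutions is not boundedly generated. The first step is to express centrality modulo
$T^{(3)}$ by a single multilinear equation.

\begin{lemma}\label{psi}
There is a multilinear polynomial $\psi(g_1,\ldots,g_{21};y)$, with integer coefficients, that has the following properties.
\begin{enumerate}
\item[(i)] $\psi\equiv[g_1\cdots g_{21},y]$ modulo $T^{(3)}$.
\item[(ii)] If $f\in F$ is central modulo $T^{(3)}$, and $y$ is a variable outside $X$, then there is a tensor
$\sum b_1\otimes\cdots\otimes b_{21}\in F^{\otimes21}$ such that $\sum b_1\cdots b_{21}=f$ and $\sum\psi(b_1,\ldots,b_{21};y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $[a,b,c]g=g[a,b,c]+[[a,b],c,g]$, the ideal $T^{(3)}$ is spanned by the elements $h_0[h_1,h_2,h_3]$ in which the $h_i$ are monomials. For
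$0\le l\le3$, let $\psi_l(h_0,\ldots,h_4;y)$ be obtained from this expression by replacing $h_l$ with $h_lyh_4$. Then $\psi_l(1,\ldots,1;y)=0$.
Every element of $T^{(3)}$ that is linear in $y$ has the form $\sum_l\psi_l(t^{(l)};y)$, with $t^{(l)}\in F^{\otimes5}$.

Divide $g_2,\ldots,g_{21}$ into four groups of five. Evaluate $\psi_l$ on group $l$, let $\gamma_l$ be the product of the other sixteen $g_i$, and
put
$$
 \psi=[g_1\cdots g_{21},y]-\sum_{l=0}^3\gamma_l\psi_l.
$$
Then (i) holds. For (ii), write $[f,y]=\sum_l\psi_l(t^{(l)};y)$, and let $a_l\in F$ be the image of $t^{(l)}$ under multiplication. Let
$\hat t^{(l)}\in F^{\otimes21}$ have $t^{(l)}$ in group $l$ and 1 in the other places. The required tensor is
$(f-\sum_la_l)\otimes1^{\otimes20}+\sum_l\hat t^{(l)}$.
\end{proof}

Write $\psi=\sum_\mu c_\mu L_\mu yL'_\mu$, where the $c_\mu$ are integers and each word $L_\mu L'_\mu$ contains every $g_i$ exactly once.

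Divide the positions $1,\ldots,r$ into 23 consecutive blocks of size $n$, and let $Y\le S_r$ be the subgroup that preserves each block. Call the last
positions of the first 21 blocks \emph{marked}. Given $z$ and $b=(b_1,\ldots,b_{21})$, let $t(z,b)$ be the tensor with $b_i$ in the $i$th marked position
and $z$ in every unmarked position. We call a tensor \emph{admissible} if it is symmetric in the unmarked positions. The admissible tensors are precisely
the sums of tensors $t(z,b)$. For $n\times n$ matrices $z$ and $b_i$, we write
$$
 G_i=b_i\adj(z),\qquad G=(G_1,\ldots,G_{21}).
$$

\begin{lemma}\label{cramer}
There are integers $\gamma_\sigma$, $\sigma\in S_r$, with the following property. For rows $\xi_1,\ldots,\xi_r$ and columns $\phi_1,\ldots,\phi_r$ of
length $n$, define a linear function on $M_n(k)^{\otimes r}$ by
$$
 \Phi(t_1\otimes\cdots\otimes t_r)=\sum_{\sigma\in S_r}\sum_{\tau\in Y}\gamma_\sigma\sgn(\tau)\prod_{i=1}^r(\xi_{\sigma(i)}t_i\phi_{\tau(i)}).
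$$
If $t=\sum t(z,b)$ is admissible, then $\Phi(t)=0$ for all choices of the rows and columns if and only if
\begin{equation}\label{psizero}
 \sum\det(z)^2\,\psi(G;y)=0\qquad\text{for all }y\in M_n(k).
\end{equation}
\end{lemma}

\begin{proof}
For a list $\omega=(\omega_1,\ldots,\omega_n)$ of rows and a matrix $C$, put
$$
 \langle\omega\mid C\rangle=\det(\omega_1,\ldots,\omega_{n-1},\omega_nC).
$$
Then $\det(\omega_1z,\ldots,\omega_{n-1}z,\omega_nb_i)=\langle\omega\mid G_i\rangle$. This is clear for invertible $z$, and follows for all $z$ by density. Put
$G_{22}=G_{23}=\det(z)\cdot1$, and let $\Delta$ be the product of the determinants of the 23 blocks of columns. For $t=t(z,b)$ and fixed $\sigma$, the signed sum
over $\tau$ is
\begin{equation}\label{blocks}
 \Delta\prod_{i=1}^{23}\langle\omega^{\sigma,i}\mid G_i\rangle,
\end{equation}
where $\omega^{\sigma,i}$ is the $i$th block of $(\xi_{\sigma(1)},\ldots,\xi_{\sigma(r)})$.

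For a second list $\zeta$ of $n$ rows, Cramer's rule gives
$$
 \det(\zeta)\langle\omega\mid CC'\rangle=\sum_{j=1}^n(-1)^{n-j}
 \langle\zeta_1,\ldots,\widehat{\zeta_j},\ldots,\zeta_n,\omega_n\mid C\rangle\,\langle\omega_1,\ldots,\omega_{n-1},\zeta_j\mid C'\rangle.
$$
By induction, $\det(\zeta^1)\cdots\det(\zeta^{s-1})\langle\omega\mid C_1\cdots C_s\rangle$ is a fixed integer combination of products
$\langle\,\cdot\mid C_1\rangle\cdots\langle\,\cdot\mid C_s\rangle$, each of which uses the same $sn$ rows in some order.

Let $\omega^1,\ldots,\omega^{23}$ be the blocks of $(\xi_1,\ldots,\xi_r)$. For each $\mu$, apply the last observation to the two nonempty words $G_{22}L_\mu(G)$ and
$G_{23}L'_\mu(G)$. Together they have 23 letters, so they need 21 lists $\zeta$, and we use $\omega^1,\ldots,\omega^{21}$ for these. Comparing with
(\ref{blocks}), we obtain integers $\gamma_\sigma$ for which
$$
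 \Phi(t(z,b))=\Delta\prod_{i=1}^{21}\det(\omega^i)\cdot\det(z)^2\sum_\mu c_\mu\langle\omega^{22}\mid L_\mu(G)\rangle\langle\omega^{23}\mid L'_\mu(G)\rangle.
$$
The functionals $\langle\omega\mid\cdot\,\rangle$ span the dual of $M_n(k)$. So $\Phi(t)$ vanishes for all rows and columns if and only if
$\sum\det(z)^2\sum_\mu c_\mu L_\mu(G)\otimes L'_\mu(G)=0$, and this is equivalent to (\ref{psizero}).
\end{proof}

\begin{definition}\label{system}
The system $\Sigma$ has unknowns $t_{\sigma,\tau,\kappa}$, for $\sigma,\tau,\kappa\in S_r$. Let $m(\sigma,\tau,\kappa)\in S(Q_0)$ be the image of
$t_{\sigma,\tau,\kappa}$ under the linear map
$$
 t_1\otimes\cdots\otimes t_r\longmapsto\prod_{i=1}^r(e_{\sigma(i)}u\,t_i\,vf_{\tau(i)})\prod_{i=1}^r(e_{r+\kappa(i)}f_{r+i}).
$$
Let $B_1$, $B_2$ and $B_3$ be the costs of the types $(1,r,rn)$, $(r,1,rn)$ and $(r,n,n)$, so that
$$
 B_1=r^2n-1,\quad B_2=(r-1)r^2n+rn-1,\quad B_3=(r-1)r^2n+(n-1)rn+n-1.
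$$
The equations of $\Sigma$ are
\begin{align}
 m(\sigma,\tau,\kappa)-m(1,\tau,1)&\in I_0(B_1),\label{E1}\\
 \textstyle\sum_\kappa\sgn(\kappa)\bigl(m(1,\tau,\kappa)-m(1,1,\kappa)\bigr)&\in I_0(B_2),\label{E2}\\
 m(\theta,\theta,1)-m(1,1,1)&\in I_0(B_1),\label{E3}\\
 \textstyle\sum_{\sigma}\sum_{\tau\in Y}\sum_\kappa\gamma_\sigma\sgn(\tau)\sgn(\kappa)\,m(\sigma,\tau,\kappa)&\in I_0(B_3).\label{E4}
\end{align}
In (\ref{E1}) and (\ref{E2}), the free indices run over $S_r$. In (\ref{E3}), $\theta$ runs over the permutations that fix every marked position.
\end{definition}

\begin{lemma}\label{solutions}
\begin{enumerate}
\item[(i)] Let $t=\sum t(z,b)\in F^{\otimes r}$ be admissible, and suppose that (\ref{psizero}) holds under every unitary homomorphism $F\to M_n(k)$. Then giving every
unknown the value $t$ solves $\Sigma$.
\item[(ii)] For any solution of $\Sigma$, the image of $t_{1,1,1}$ in $R^{\otimes r}$ is admissible, and it satisfies (\ref{psizero}) under every unitary homomorphism
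$R\to M_n(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A representation of cost at most $B_1$ has $\dim V_\va=1$. Then $\sigma$ and $\kappa$ do not affect the value, and (\ref{E1}) follows. Equation (\ref{E3}) holds because
$t$ is admissible.

In (\ref{E2}) and (\ref{E4}), the sum over $\kappa$ produces the factor $\det(e_{r+i}f_{r+j})_{i,j=1}^r$, which is zero if $\dim V_\va<r$. So assume that $\dim V_\va\ge r$. If
the cost is at most $B_2$, then $\dim V_\vb=1$. In that case $\tau$ does not affect the value, and (\ref{E2}) follows.

In (\ref{E4}), the sum over $\tau$ is a combination of products of $n\times n$ determinants, which are zero if $\dim V_\vb<n$ or $\dim V_\vx<n$. The only other type of cost at most
$B_3$ is $(r,n,n)$, and for this type Lemma \ref{cramer} applies.

(ii) We use the functionals (\ref{coefficient}), with $\delta=n$. First take type $(1,r,rn)$. Let all the $e_i$ and all the $f_{r+i}$ be 1, let $u=\sum_i\xi_i$, and let
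$vf_{\tau(i)}=\phi_i$. Then (\ref{E1}) gives $t_{\sigma,\tau,\kappa}\equiv t_{1,\tau,1}$ modulo $\cN_n$.

Next take type $(r,1,rn)$. For $i\le r$, let $e_i=e_{r+i}$ be the $i$th basis vector of $V_\va$, and let $f_{r+i}$ be its coordinate functional. Let $e_iu=\xi_i$, $f_i=1$, and
$v=\sum_i\phi_i$. Only $\kappa=1$ contributes to (\ref{E2}), and we get $t_{1,\tau,1}\equiv t_{1,1,1}$. Thus every unknown is congruent to $t=t_{1,1,1}$ modulo $\cN_n$.

Now use the first family of representations again, with $vf_i=\phi_i$. Then (\ref{E3}) shows that, modulo $\cN_n$, the tensor $t$ is invariant under every $\theta$. Hence its image in
$R^{\otimes r}=F^{\otimes r}/\cN_n$ is admissible.

Finally, take type $(r,n,n)$, with the $e_i$ and $f_{r+i}$ as in the second family. The rows $e_iu$ and the columns $vf_i$ can be chosen arbitrarily, and every unknown may be replaced by
$t$. So (\ref{E4}) says that $\Phi(t)=0$ for all rows and columns, and Lemma \ref{cramer} gives (\ref{psizero}).
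\end{proof}

\begin{proposition}\label{unbounded}
The space of solutions of $\Sigma$ is not boundedly generated.
\end{proposition}

\begin{proof}
Given a solution, write the image of $t_{1,1,1}$ in $R^{\otimes r}$ as $\sum t(z,b)$, with $z,b_i\in R$, and put
$$
 \Theta=\sum\det(z)^2\,G_1\cdots G_{21}\in\widetilde R.
$$
The expression $\det(z)^2G_1\cdots G_{21}$ is multilinear in the $b_i$. It is a homogeneous polynomial in the entries of $z$ of degree $2n+21(n-1)=r-21$, which is the number of unmarked
positions. So it is the value at $t(z,b)$ of a linear map from the admissible tensors of $M_n(k)^{\otimes r}$ to $M_n(k)$. It follows that $\Theta$ is well defined. It depends linearly on
the solution, in a way that preserves degrees and commutes with substitutions. By Lemma \ref{zubkov}, we may map $\Theta$ to an element $\overline\Theta$ of $F/U$, and these properties persist.

By Lemma \ref{solutions} (ii), equation (\ref{psizero}) holds in $\widetilde R$, with any generic matrix in the place of $y$. Map this equation to $F/U$, in which all triple commutators vanish.
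Lemma \ref{psi} (i) then shows that $[\overline\Theta,y]=0$. Thus $\overline\Theta\in Z/U$.

On the other hand, apply Lemma \ref{psi} (ii) to $f=w_m$, and let $t=\sum t(1,b)$. By Lemma \ref{solutions} (i), $t$ gives a solution, and for this solution $\overline\Theta=w_m+U$.

If the solutions were spanned by the images of solutions of degree at most $D$, then every $w_m$ would lie in the span of $U$ and the images of elements of $Z$ of degree at most $D$. For $2mp>D$,
this contradicts Proposition \ref{centre}.
\end{proof}

\begin{theorem}\label{main}
For each prime $p$ there is an integer $N_0(p)$ such that, for every infinite field $k$ of characteristic $p$ and every $N\ge N_0(p)$, the following hold.
\begin{enumerate}
\item[(i)] The $T$-ideal $T(M_N(k))$ is not finitely based.
\item[(ii)] $CP(M_N(k))$ is not finitely generated as a $T$-subalgebra. In particular, it is not finitely based as a $T$-space.
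\end{enumerate}
\end{theorem}

\begin{proof}
The system $\Sigma$ depends only on $p$. Let $(Q,B)$ be the pair that Proposition \ref{realization} attaches to it, and put
$$
 N_0(p)=2B+2+\sum_{c\ne\vo}\wt(c).
$$
By Proposition \ref{unbounded}, $I(Q,B)$ is not boundedly generated. So for $N\ge N_0(p)$, the hypothesis of Proposition \ref{transfer} fails for every $D$. This proves (i).

Suppose that $CP(M_N(k))$ is generated as a $T$-subalgebra by polynomials $g_j$ of degree less than $D$. If $y$ is a variable that does not occur in $g_j$, then $[y,g_j]$ is an identity of degree
at most $D$. Each $h\in T(M_N(k))$ lies in $CP(M_N(k))$, and so is a linear combination of products of values of the $g_j$. By the Leibniz rule, $[f,h]$ lies in the $T$-ideal generated by the $[y,g_j]$,
for every $f\in F$. Thus the hypothesis of Proposition \ref{transfer} holds, which is a contradiction.
\end{proof}

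\begin{corollary}\label{anyfield}
Let $k$ be any field of characteristic $p>0$, let $K\supseteq k$ be an infinite field, and let $N\ge N_0(p)$. Then the central polynomials of the $k$-algebra $M_N(K)$ are not finitely generated as a
$T$-subalgebra.
\end{corollary}

\begin{proof}
A polynomial is an identity of $M_N(K)$ if and only if it vanishes on generic matrices. This is a system of linear conditions over the prime field, so the identities with coefficients in $K$ are spanned
over $K$ by those with coefficients in $k$. If the corollary were false, then the last paragraph of the preceding proof, followed by extension of scalars, would give the hypothesis of Proposition
\ref{transfer} over $K$. We have seen that this is impossible.
\end{proof}

\section{For a finite algebra $A$, $CP(A)$ is finitely based}

Kruse \cite{Kr} and L'vov \cite{Lv} proved that $T(A)$ is finitely based when $A$ is a finite-dimensional associative algebra over a finite field; see also \cite{BCD}. We extend this to $T$-spaces.

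\begin{proposition}\label{finite}
If $k$ is finite and $A$ is a finite-dimensional associative $k$-algebra, then every $T$-space that contains $T(A)$ is finitely based.
\end{proposition}

\begin{proof}
A $T$-space of $F$ is the sum of its intersections with $k$ and with $\kzerox$, so we may work in $\kzerox$. If the polynomials $f$ generate $T(A)$ as a $T$-ideal, then the polynomials $f$, $yf$, $fz$ and
$yfz$ generate it as a $T$-space. So $T(A)$ is finitely based as a $T$-space. Let $R_m$ be the relatively free nonunitary algebra of rank $m$ in the variety of $A$; it is finite. It suffices to find $l$ such
that, for every $m$, the identity map of $R_m$ is a linear combination of endomorphisms that factor through $R_l$. For then every $T$-space is generated, modulo $T(A)$, by its elements in $l$ variables, and these
form a finite set modulo $T(A)$.

Let $\delta=\dim A$. As $R_m$ is a subdirect product of finitely many subalgebras of $A$, its radical $J$ satisfies $J^{\delta+1}=0$, and the simple components of $R_m/J$ have dimension at most $\delta$. Write
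$R_m=S\oplus J$, where $S=\bigoplus S_i$ and the $S_i$ are simple. The algebra $S^+$ obtained by adjoining an identity to $S$ is separable, so $J=M\oplus J^2$, where $M=\bigoplus M_j$ is a direct sum of simple
$S^+$-bimodules. Each $M_j$ has dimension at most $\delta^2$, and at most two of the $S_i$ act on it nontrivially.

Let $\widehat R=S\oplus M\oplus\cdots\oplus M^{\otimes\delta}$ be the truncated tensor algebra over $S^+$, and let $R'$ be its quotient by the values of $T(A)$. The natural surjection $R'\to R_m$ has its kernel in
the square of the radical. It splits, because $R_m$ is relatively free. The image of a splitting covers $R'$ modulo the square of the radical, and so it is all of $R'$. Thus $R'\cong R_m$, and every endomorphism of
$\widehat R$ induces one of $R_m$.

Call the $S_i$ and the $M_j$ \emph{pieces}. The algebra $\widehat R$ is the direct sum of the $S_i$ and of tensor products of the $M_j$. The \emph{support} of such a summand consists of its factors and of the $S_i$ that
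act nontrivially on one of them. It has at most $3\delta$ members. For a set $\mathcal E$ of pieces, let $\varepsilon_{\mathcal E}$ be the projection onto the sum of the summands whose support lies in $\mathcal E$.
The support of a nonzero product of two summands is the union of their supports, so $\varepsilon_{\mathcal E}$ is an algebra endomorphism. By inclusion and exclusion, the identity map is an integer combination of the
$\varepsilon_{\mathcal E}$ with $|\mathcal E|\le3\delta$. The image of each of these is generated by at most $l=3\delta^3$ elements. Since $R_m$ is relatively free, the induced endomorphism of $R_m$ factors through $R_l$.
\end{proof}

\begin{theorem}\label{classification}
For a field $k$, the following are equivalent.
\begin{enumerate}
\item[(i)] $k$ is infinite and of positive characteristic.
\item[(ii)] $CP(A)$ is not finitely based for some finite-dimensional associative $k$-algebra $A$.
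\item[(iii)] $T(A)$ is not finitely based for some finite-dimensional associative $k$-algebra $A$.
\item[(iv)] For all sufficiently large $N$, $T(M_N(k))$ is not finitely based, and $CP(M_N(k))$ is not finitely generated as a $T$-subalgebra.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{main}, (i) implies (iv), and (iv) implies both (ii) and (iii). In characteristic zero, (ii) and (iii) are false by \cite{Sh01} and \cite{Ke}. Over a finite field, they are false by Proposition
\ref{finite} and \cite{Kr,Lv}.
\end{proof}

\end{document}
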